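\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\pF}{\mathcal F}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\creg}{c^{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ssu}{SS}

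\begin{document}

\title{Springer Theory for Arbitrary Polar Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G\,|\,V$ be a polar representation of a connected reductive group,
and $f$ its quotient map. Grinberg described the nearby cycles of $f$
when $G\,|\,V$ is visible or of rank one. He conjectured that the Thom
condition needed to define them holds in general.

We prove this conjecture, and extend his theorem to every polar
representation and every local system on the general fiber of $f$.
The Fourier transform of the nearby cycles is an intersection homology
sheaf. For irreducible coefficients we give the endomorphism ring by
generators and relations, determine the holonomy, and compute the
relations from $b$-functions. We also prove the conjecture of Dadok and
Kac that the Weyl group is generated by the Weyl groups of the rank one
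slices.
\end{abstract}

\section{Introduction}

Let $f:\C^d\to\C^r$ be a dominant polynomial map, and $E=f^{-1}(0)$.
When a smooth fiber of $f$ approaches $E$ along an arc, it leaves on $E$
a perverse sheaf of nearby cycles. For $r>1$ this sheaf may depend on
the arc. It does not if $E$ has a stratification satisfying Thom's
$\mathrm A_f$ condition. We then have a single sheaf $P$, on which the
local fundamental group of the set of regular values acts, and we may
ask for the structure of $P$ and of this action.

For the adjoint quotient of a semisimple Lie algebra, the answer is
Springer theory. The ring $\End(P)$ is the group algebra of the Weyl
group, and the Fourier transform of $P$ is an intersection homology
sheaf (see [HK]). Grinberg [Gr2, Theorem 3.1] found a generalization to
the polar representations $G\,|\,V$ of Dadok and Kac [DK], under the
hypothesis that $G\,|\,V$ is of rank one or {\em visible}, i.e., has
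finitely many orbits in $E$. He proved that $\pF P$ is again an
intersection homology sheaf, and that $\End(P)$ is a quotient of
dimension $|W|$ of the braid group algebra of the Weyl group $W$. The
hypothesis serves to produce an $\mathrm A_f$ stratification, and he
conjectured that one always exists [Gr2, Section 3.3].

Later work has concentrated on twisted coefficients. Grinberg, Vilonen,
and Xue treated symmetric pairs in [GVX1]. In [GVX2] they treat
equivariant local systems of rank one, for stable polar representations
which are visible or of rank one. They make two further assumptions, one
of which is equivalent to Conjecture 2 of [DK, p.~521]. (A weaker form
of that conjecture is proved for graded Lie algebras in [AS].) Their
Hecke relations are defined topologically, with no general formula.
Vilonen and Xue [VX] obtain the relations from $b$-functions for certain
nonstable graded Lie algebras, under conditions on the roots. The
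$b$-functions of rank one slices also enter the construction of the
radial parts map in [BLNS].

In this paper we assume only that $G\,|\,V$ is polar. We prove the
conjecture of Grinberg (Theorem \ref{af}) and that of Dadok and Kac
(Theorem \ref{local}). Our main result, Theorem \ref{main}, concerns the
nearby cycles $P(L)$ of any local system $L$ on the general fiber, of
any rank, equivariant or not. For irreducible $L$ it reads
\[
\End P(L)\cong\cH_L,\qquad
\pF P(L)\cong\IC\bigl((V^*)^{rs},\,
\eps\otimes(\cH_L\otimes_{\cA_L}\cI(L))\bigr).
\]
Here $\cI(L)$ is the local system induced from $L$, $\eps$ is an
orientation character, $\cA_L$ is a twisted group algebra of a subgroup
of the braid group, and $\cH_L$ is its quotient by Hecke relations. The
relations are read off from the determinant of a matrix $b$-function.
For constant coefficients, $\End(P)$ is the Hecke algebra of $W$ whose
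parameters are the numbers $e^{2\pi i\beta}$, with $\beta$ running over
the roots of the $b$-functions of the rank one slices.

The plan of the proof is Grinberg's: we apply Picard--Lefschetz theory
to a linear function on the general fiber, play two commuting monodromy
actions against each other, and reduce to rank one. We replace his
analysis at infinity [Gr1] by an estimate of singular support, which
works in the same way for all coefficients and in the nonstable case.
No classification of polar representations is used. We do not determine
the composition factors of $P(L)$, and we do not treat the singular
coefficient sheaves considered for graded Lie algebras in [VX].

\section{Background}

{\bf Notations.} A sheaf is a complex of sheaves of $\C$ vector spaces,
and all functors are derived. We write $\psi$ for nearby cycles, $\pF$
for the Fourier--Sato transform, and $\ssu$ for singular support, as in
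[KS]. Shifts in degree are usually omitted. In a product of two loops,
the second is traced first.

\subsection{Polar Representations}

Let $G$ be a connected reductive group over $\C$, with Lie algebra
$\fg$. A representation $G\,|\,V$ is {\em polar} if, for some $x_0$ with
closed orbit, the space $c=\{x\mid\fg\cdot x\subset\fg\cdot x_0\}$ has
the same dimension as $Q=\operatorname{Spec}\C[V]^G$. We fix such a
{\em Cartan subspace} $c$, and put $d=\dim V$, $r=\dim c$. Let $Z$ be
the pointwise stabilizer of $c$, with Lie algebra $\fz$, and
$W=N_G(c)/Z$. Let $f:V\to Q$ be the quotient map and $E=f^{-1}(0)$. Write
$\creg$ for the set of points of $c$ with trivial stabilizer in $W$, and
set $Q^{reg}=f(\creg)$, $V^\circ=f^{-1}(Q^{reg})$.

\begin{prop}[{[DK, Section 2], [Gr2, Section 2.3]}]\label{polar}
(i) $W$ is a finite complex reflection group, $Q=c/W$, the closed orbits
are those meeting $c$, and all fibers of $f$ have dimension $d-r$.

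(ii) There are a compact form $K\subset G$ and a $K$-invariant Hermitian
product on $V$, for which each vector of $c$ is of minimal length in its
orbit. The groups $Z$ and $N_G(c)$ are the complexifications of their
intersections with $K$. They preserve an orthogonal decomposition
$V=c\oplus\fg\cdot c\oplus U$.

(iii) Let $y\in\creg$. The stabilizer of $y$ is $Z$, and
$\fg\cdot y=\fg\cdot c$. The map $(g,u)\mapsto g(y+u)$ identifies
$G\times^ZU$ with the fiber of $f$ through $y$. The map $f$ is smooth
along this fiber, whose tangent space at $g(y+u)$ is
$g(\fg\cdot c\oplus U)$.
\end{prop}

The antilinear map $x\mapsto\bar x=\langle\,\cdot\,,x\rangle$ carries
$G$-orbits in $V$ to $G$-orbits in $V^*$. So the proposition also holds
for $V^*$, with $c^*=\bar c$, $U^*=\bar U$, and the same $Z$ and $W$. In
particular,
\begin{equation}\label{min}
\|l\|\le\|gl\|\qquad(l\in c^*,\ g\in G).
\end{equation}
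The set $Y^\circ=G\cdot(c^*)^{reg}$ is a closed submanifold of
$(V^*)^\circ$. Let $Y$ be its closure in $V^*$. Theorem \ref{local} will
show that $Y^\circ$ equals $(V^*)^{rs}$, the union of the closed orbits
of largest dimension.

The inclusion $K\cdot\creg\to V^\circ$ and the map
$K\cdot\creg\to Y^\circ$, $x\mapsto\bar x$, are homotopy equivalences. We
use them to identify local systems on these three spaces. Let $\eps$ be
the rank one local system of orientations of the $K$-orbits in
$K\cdot\creg$.

Put $O=G/Z$ and $X=\{(x,y)\in V\times\creg\mid f(x)=f(y)\}$. By (iii),
$X\cong(G\times^ZU)\times\creg$. We write $\phi:X\to O$ for the map
$(g(y+u),y)\mapsto gZ$. It is $W$-equivariant, where $W$ acts on $X$
through $y$, and on $O$ by right translations. Also by (iii),
\begin{equation}\label{conormal}
T^*_X(V\times c)=\{(g(y+u),\,y;\ gl,\,-l)\mid
g\in G,\ y\in\creg,\ u\in U,\ l\in c^*\}.
\end{equation}

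\subsection{Singular Support}

We will use the following standard facts.

(S1) Suppose a sheaf $A$ is extended by zero from the complement of a
smooth hypersurface $t=0$. Then each point of $\ssu(A)$ over $t=0$ is a
limit of points of $\ssu(A)$ over $t\neq0$, modified by multiples of
$dt$ [KS, Proposition 6.3.2].

(S2) The Fourier transform on a vector bundle is an equivalence on conic
sheaves. It commutes with base change, and with duality up to the
antipodal map [KS, Section 3.7]. It preserves singular support, under
the identification $(x,\xi)\mapsto(\xi,-x)$ in the fiber variables
[KS, Theorem 5.5.5]. On a complex bundle it preserves perversity
[KS, Proposition 10.3.18].

(S3) A sheaf is locally constant along the fibers of a submersion if its
singular support annihilates them. It is constructible for a smooth
divisor and its complement if its singular support lies in the two
conormal bundles. For a sheaf supported on a closed submanifold, the
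singular support in the submanifold is obtained by restricting covectors
[KS, Sections 5.4, 8.4].

(S4) Let $B$ be a perverse sheaf on $\C$, whose singular points $\tau_i$
have distinct imaginary parts. Let $M$ be its stalk far to the right, and
$\Phi_i$ its vanishing cycles at $\tau_i$. Variation, followed by
transport along a horizontal ray, gives $\var_i:\Phi_i\to M$. The complex
$\bigoplus\Phi_i\to M$ computes $R\Gamma_c(\C,B)$. The monodromy around
$\tau_i$ differs from the identity by a map which factors through
$\var_i$.

\subsection{Hecke Algebras}

Fix $v\in\creg$, and let $B_W=\pi_1(Q^{reg},f(v))$. A braid lifts to a
path from $v$ to $w^{-1}v$ for some $w\in W$, and this defines a
homomorphism $B_W\to W$. The pointwise stabilizer of a reflection
hyperplane $c_\sigma$ is cyclic, of order $n_\sigma$, say. Its generator
$\sigma$ with eigenvalue $e^{2\pi i/n_\sigma}$ is called a
{\em primitive reflection}. A {\em braid generator} $\hat\sigma$ follows
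the image of a path from $v$ to the vicinity of a general point of
$c_\sigma$, goes once counterclockwise around $f(c_\sigma)$, and returns.
Any two braid generators for $\sigma$ are conjugate by a pure braid.

The next statement is the freeness conjecture of Brou\'e, Malle, and
Rouquier over $\C$. It is the work of many authors; see [Et].

\begin{thm}\label{bmr}
Impose on each $\hat\sigma$ a monic relation of degree $n_\sigma$ with
non-zero constant term, depending only on its conjugacy class. The
resulting quotient of $\C[B_W]$ has dimension $|W|$.
\end{thm}

We also need an elementary remark. Suppose a reflection $\rho$ permutes
a finite set of hyperplanes. Then it multiplies the product of their
equations by $\det\rho^{-1}$ if its own hyperplane is in the set, and by
$1$ otherwise. To see this, remove the equation of that hyperplane and
restrict to it.

\section{The Main Theorem}

\subsection{Statement of the Theorem}

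From now on, $G\,|\,V$ is an arbitrary polar representation. A pair
$(V^\circ,S)$ satisfies the $\mathrm A_f$ condition if every limit, at a
point of $S$, of covectors conormal to the fibers of $f|_{V^\circ}$ is
conormal to $S$.

\begin{thm}\label{af}
Every fiber of $f$ has a $G$-invariant algebraic Whitney stratification
such that $(V^\circ,S)$ satisfies the $\mathrm A_f$ condition for each
stratum $S$.
\end{thm}

For the fiber $E$, this is Grinberg's conjecture. It has the usual
consequence (cf.\ [Gr2, Proposition 2.4]):

\smallskip
\noindent$(*)$ {\em Let $x\in E$, and let $\delta>0$ be small. The fibers
of $f$ over the points of $Q^{reg}$ close to $0$ are transverse to the
$\delta$-sphere about $x$. Their intersections with the $\delta$-ball,
the Milnor fibers, form a locally trivial fibration, whose fiber homotopy
type near $0$ is independent of $\delta$.}
\smallskip

The general fiber $F=f^{-1}(f(v))$ is a vector bundle over $O$, so we
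identify local systems on $F$ and on $O$. Let $L$ be one of finite rank,
and write $wL$ for its translate by $w\in W$. Pull $L$ back to
\[
\tilde X=\{(x,t,y)\in V\times\C^*\times\creg\mid(x,ty)\in X\},
\]
and apply $\psi_t$. We obtain a sheaf $\cP(L)$ on $E\times\creg$. By
$(*)$ it is locally constant in $y$, and its restriction to
$E\times\{y\}$ is the perverse sheaf $P_y(L)$ of nearby cycles along the
arc $t\mapsto f(ty)$. Set $P(L)=P_v(L)$. We have
$P_{w^{-1}v}(L)=P(wL)$. Thus transport along a braid $b$ with image $w$
gives an isomorphism
\[
\mu(b):P(L)\to P(wL),
\]
which is natural in $L$ and multiplicative in $b$.

Let $\tilde c$ be the space of homotopy classes of paths in $\creg$
ending at $v$. Pull $L$ back to $X\times_{\creg}\tilde c$, and take the
direct image with proper supports under the covering map to $V^\circ$.
This is the local system $\cI(L)$ induced by $L$ from $\pi_1(F)$ to
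$\pi_1(V^\circ)$. Moving the end point $v$ defines
$\mu(b):\cI(L)\to\cI(wL)$ as before.

Now let $L$ be irreducible. Let $W_L\subset W$ be the stabilizer of its
isomorphism class, and $B_L\subset B_W$ the preimage of $W_L$. Consider
the pairs $(b,\alpha)$, where $b\in B_L$ has image $w$, and
$\alpha:wL\to L$ is an isomorphism. They form a central extension
$\hat B_L$ of $B_L$ by $\C^*$, pulled back from $W_L$. Let $\cA_L$ be the
corresponding twisted group algebra. It acts on $P(L)$ and on $\cI(L)$,
with $(b,\alpha)$ acting as $\alpha\circ\mu(b)$.

For a braid generator $\hat\sigma$, let $e_\sigma$ be the least positive
integer with $\sigma^{e_\sigma}\in W_L$. Choose a lift
$T_\sigma\in\hat B_L$ of $\hat\sigma^{e_\sigma}$, and let $R_\sigma$ be
its minimal polynomial on $P(L)$. Set
\[
\cH_L=\cA_L/\langle R_\sigma(T_\sigma)\rangle,
\]
where $\hat\sigma$ runs over all braid generators. The ideal does not
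depend on the lifts.

\begin{thm}\label{main}
Let $G\,|\,V$ be any polar representation, and $L$ any local system of
finite rank on $F$.

(i) We have $\pF P(L)\cong\IC(Y^\circ,M(L))$, for a local system $M(L)$
of rank $|W|\cdot\rank L$.

(ii) There are lifts $b_w\in B_W$ of the elements $w\in W$, such that for
all $L$ and $L'$ the map
\[
\bigoplus_{w\in W}\Hom(L,wL')\to\Hom(P(L),P(L')),\qquad
(\alpha_w)\mapsto\sum_w\mu(b_w)^{-1}P(\alpha_w),
\]
is bijective.

Assume in the remaining parts that $L$ is irreducible.

(iii) The polynomial $R_\sigma$ has degree $n_\sigma/e_\sigma$. The
monodromy action gives an isomorphism $\cH_L\cong\End P(L)$, and this
algebra has dimension $|W_L|$.

(iv) There is an $\cH_L$-linear isomorphism
$M(L)\cong\eps\otimes(\cH_L\otimes_{\cA_L}\cI(L))$.

(v) Let $B_\sigma(s)$ be the matrix $b$-function attached to $T_\sigma$
by equation (\ref{bmatrix}) below, and let $m$ be its size. Then
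\[
R_\sigma(z^{e_\sigma})^m=\prod_\beta\,(z-e^{2\pi i\beta}),
\]
where $\beta$ runs over the roots of $\det B_\sigma(s)$, with
multiplicities.
\end{thm}

Let us spell out the case of constant coefficients, where $m=1$. Let
$f_\sigma$ be the basic invariant of the rank one slice at $c_\sigma$,
and $f_\sigma^*$ that of its dual (see Section 5). Define $b_\sigma$ by
$f^*_\sigma(\partial)f_\sigma^{s+1}=b_\sigma(s)f_\sigma^s$.

\begin{cor}\label{const}
For any polar representation, the sheaf $P=P(\C)$ satisfies
\[
\End(P)\cong\cH=\C[B_W]\Big/\Bigl\langle\,\prod_{b_\sigma(\beta)=0}
(\hat\sigma-e^{2\pi i\beta})\Bigr\rangle,
\]
the roots being counted with multiplicities. We have
$\pF P\cong\IC((V^*)^{rs},M)$, where the fiber of $M$ is the left regular
$\cH$-module, and $\gamma\in\pi_1(V^\circ)$ acts as right multiplication
by $\eps(\gamma)f_*(\gamma)^{-1}$.
\end{cor}

This removes the hypothesis from [Gr2, Theorem 3.1], and identifies the
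polynomials and the holonomy left undetermined there.

\subsection{Examples}

\begin{ex}{\bf Classical $b$-Functions.}
Up to a constant, the $b$-function of a quadric in $n$ variables is
$(s+1)(s+n/2)$, and that of the symmetric $n\times n$ determinant is
$\prod_{j=1}^n(s+(j+1)/2)$. Corollary \ref{const} gives the relations
$(z-1)(z-(-1)^n)$ and
$(z-1)^{\lceil n/2\rceil}(z+1)^{\lfloor n/2\rfloor}$, in agreement with
[Gr2, Section 3.2].
\end{ex}

\begin{ex}{\bf Spinor Coefficients.}
Let $G=Spin_n$ act on traceless symmetric $n\times n$ matrices, with
$n\ge3$ odd. Then $W$ is the symmetric group, and $Z=\pi_1(F)$ is
extraspecial of order $2^n$. Let $L$ be its unique faithful irreducible
representation. It has rank $2^{(n-1)/2}$, and $W_L=W$. Each slice is
$\C^2$, with $f_\sigma=x_1x_2$. The loop in the general fiber of
$f_\sigma$ acts on $L$ with square $-1$. So we may compute with a section
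$x_1^{a_1}x_2^{a_2}$, where $a_1-a_2\equiv\pm1/4$ modulo $\Z$. This gives
$B_\sigma(s)=(s+1+a_1)(s+1+a_2)$, and the roots of $R_\sigma$ have ratio
$\pm i$. Since $R_\sigma$ is not even, the argument of Section 4.4 shows
that $\hat B_L$ splits. Hence $\End P(L)$ is the Hecke algebra of the
symmetric group at $q=i$.
\end{ex}

\subsection{A Remark on the Degree of Generality}

In Theorem \ref{af}, polarity cannot be weakened to the requirement that
$Q$ be smooth and $f$ equidimensional. Let $SO_n$, $n\ge4$, act on pairs
of vectors $(x_1,x_2)$. The quotient map is the Gram matrix, and it has
both properties. Take isotropic vectors $p,p'$ with $p\cdot p'=1$. Some
stratum of $E$ contains an open piece of the curve $z\mapsto(p,zp)$, and
is therefore tangent to $(0,p)$ there. Fix such a $z$. For $\delta\ne0$,
the point $(p,zp+\delta p')$ lies on a regular fiber. The differential at
this point of the invariant $(x_2-zx_1)^2/2\delta$ is
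$p'\cdot(dx_2-z\,dx_1)$. This covector is independent of $\delta$, and
takes the value $1$ on $(0,p)$. So $E$ has no $\mathrm A_f$
stratification.

\section{Proof of the Main Theorem}

In this section we prove Theorem \ref{af} and parts (i)--(iv) of Theorem
\ref{main}. Part (v) is proved in Section 5.

\subsection{The $\mathrm A_f$ Condition}

Let $C$ be the closure of the conormal bundle (\ref{conormal}) in
$T^*(V\times c)$. Write its points as $(x,y;\xi,-l)$. By (\ref{min}), we
have $\|l\|\le\|\xi\|$ on $C$. Fix $y_0\in c$, and let
$\Lambda\subset V\times V^*$ be the image of $C_0=C\cap\{y=y_0\}$. The
inequality makes $C_0\to V\times V^*$ proper. So $\Lambda$ is a closed
subvariety. It is $G$-invariant, and conic in $\xi$.

Let $\xi_i$ be conormal to the fiber of $f$ at $x_i\in V^\circ$, and
suppose $(x_i,\xi_i)\to(x,\xi)$ with $f(x)=f(y_0)$. Since $Q=c/W$, we can
choose $y_i\to y_0$ with $f(y_i)=f(x_i)$. Then $x_i=g_i(y_i+u_i)$ and
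$\xi_i=g_il_i$, with $l_i\in c^*$. The $l_i$ are bounded by (\ref{min}).
Passing to a subsequence, we see that $(x,\xi)\in\Lambda$.

The form $\xi\,dx-l\,dy$ vanishes on the conormal bundle, hence on a
resolution of $C$. By generic smoothness, it vanishes on the smooth part
of every subvariety of $C$. On $C_0$ we have $dy=0$. Therefore $\xi\,dx$
vanishes on the smooth part of $C_0$, and so on that of $\Lambda$.

Let $\Lambda'$ be a component of $\Lambda$, and $S'$ its projection to
$V$. At a general point $(x,\xi)$, the map $\Lambda'\to S'$ is a
submersion, so $\xi$ annihilates $T_xS'$. Thus $\Lambda'$ lies in the
closure of the conormal bundle to the smooth part of $S'$. Each $S'$ is
closed and $G$-invariant. Choose an invariant Whitney stratification of
the fiber in which each $S'$ is a union of strata. The union of the
conormal bundles to the strata is closed, so it contains $\Lambda$. This
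proves Theorem \ref{af}.\qed

\medskip
From now on, $\Lambda$ denotes the variety obtained for $y_0=0$. By
continuity, its points satisfy
\begin{equation}\label{lambda}
x\in E,\qquad\xi\in Y,\qquad\xi(\fg\cdot x)=0.
\end{equation}

\subsection{The Fourier Transform}

Let $A$ be the extension by zero to $V\times\C\times\creg$ of the
pull-back of $L$ to $\tilde X$. It is conic in $(x,t)$. It is perverse,
because the inclusion of $\tilde X$ is affine. Let $\hat A$ be its Fourier
transform on $V^*\times\C\times\creg$, for the pairing $\xi(x)-\tau t$.
All the constructions below are natural in $L$, and compatible with the
symmetry $(y,L)\mapsto(wy,wL)$.

\begin{lemma}\label{ss}
Each covector in $\ssu(\hat A)$ over $(\xi,\tau,y)$ has the form
$-x\,d\xi+t\,d\tau+\eta\,dy$, where either

(a) $t\ne0$, $x=g(ty+u)$, $\xi=gl$, $\tau=l(y)$, and $\eta=-tl$, for some
$g\in G$, $u\in U$, $l\in c^*$; or

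(b) $t=0$, $\eta=0$, and $(x,\xi)\in\Lambda$.

\noindent
The same holds for fixed $y$, with $\eta$ omitted.
\end{lemma}
\begin{proof}
By (S2), we must describe the covectors $\xi\,dx-\tau\,dt+\eta\,dy$ in
$\ssu(A)$. Over $t\neq0$ they are conormal to $\tilde X$, and
(\ref{conormal}) gives (a). Over $t=0$, by (S1), the point
$(x,t,y,\xi,\eta)$ is a limit of points of type (a). By Section 4.1,
$(x,\xi)\in\Lambda$. In type (a) we have $\|\eta\|\le|t|\,\|\xi\|$ by
(\ref{min}), so $\eta=0$ in the limit.
\end{proof}

In type (a) we also have $|\tau|\le\|\xi\|\,\|y\|$. Hence $\hat A$ is
locally constant in $\tau$ and $y$ on the set $|\tau|>\|\xi\|\,\|y\|$.

Let $p$ be the projection of $V^*\times\C\times\creg$ which forgets
$\tau$. Let $J$ be the direct image with proper supports of $\phi^*L$
under the map
\[
X\times V^*\to V^*\times\C\times\creg,\qquad
(x,y,\xi)\mapsto(\xi,\xi(x),y).
\]

\begin{lemma}\label{radon}
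(i) There is a morphism $\hat A\to J$ whose cone is a constant sheaf. We
have $p_!\hat A=0$.

(ii) On the set $\re\tau>\|\xi\|\,\|y\|$, we have
$\hat A\cong p^*\pF\cP(L)$.
\end{lemma}
\begin{proof}
Write the points of $\tilde X$ as $(tx,t,y)$, with $(x,y)\in X$. The
Fourier kernel is then the constant sheaf on the set
$\re\,t(\xi(x)-\tau)\le0$. Integrating first over $t$, we find that
$\hat A$ is the convolution in $\tau$ of $J$ with the Fourier transform
of $\C_{\C^*}$ (extended by zero to $\C$). That transform has no
compactly supported cohomology, since $\C_{\C^*}$ has zero stalk at $0$.
By the triangle $\C_{\C^*}\to\C_\C\to\C_0$, it maps to the skyscraper at
$0$ with constant cone. This proves (i).

Let $A^+$ be the restriction of $A$ to real $t>0$, and $j$ the inclusion
of this set in $V\times\R\times\creg$. The cone of $j_!A^+\to j_*A^+$ is
$\cP(L)$, placed on $t=0$. Apply the Fourier transform on $V\times\R$. The
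stalk of $\pF j_!A^+$ at $(\xi,\rho,y)$ is
\[
R\Gamma_c\bigl(\{\re\tau\le\rho\},\ J|_{\{\xi\}\times\C\times\{y\}}\bigr).
\]
It vanishes for $\rho<-\|\xi\|\,\|y\|$, because $J$ is then locally
constant on this closed half-plane. Applying this to the dual of $L$ and
using duality, we see that $\pF j_*A^+$ vanishes for
$\rho>\|\xi\|\,\|y\|$. Now restrict to the graph of
$\rho=\|\xi\|\,\|y\|+1$. Up to shifts, we get
\[
\pF\cP(L)\cong p_!(J_{\re\tau\le\rho})\cong
p_!(\hat A_{\re\tau\le\rho})\cong p_!(\hat A_{\re\tau>\rho}),
\]
where the last two steps use the two assertions of (i). On the set in
(ii), $\hat A$ is constant along the fibers of $p$, which are open
half-planes. This gives (ii).
\end{proof}

We can now prove part (i) of Theorem \ref{main}, except for the rank.
Fix $y$, and write $A_y,\hat A_y$ for the restrictions of $A,\hat A$. By
the two lemmas, $\pF P_y(L)$ is supported on $Y$, and its singular support
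comes from $\Lambda$. Let $(x,l)\in\Lambda$, with $l\in(c^*)^{reg}$. By
(\ref{lambda}), $x$ annihilates $\fg\cdot l$, so $x\in c\oplus U$. Since
$f(x)=0$, we get $x\in U$, which is the conormal space to $Y^\circ$ at
$l$. Thus, over $Y^\circ$, the covectors of type (b) are conormal to
$Y^\circ$. It follows that $\pF P_y(L)$ restricts to a local system
$M_y(L)$ on $Y^\circ$. We put $M(L)=M_v(L)$.

Let $B$ be the largest perverse quotient of $\hat A_y$ supported on
$(Y\setminus Y^\circ)\times\C$. Its singular support is a union of
irreducible components of $\ssu(\hat A_y)$. The covectors of type (a) form
an irreducible Lagrangian, whose general point lies over $Y^\circ$. So
$t=0$ on $\ssu(B)$. By (S2), the inverse Fourier transform of $B$ is a
quotient of $A_y$ supported on $t=0$. An extension by zero has no such
quotient, so $B=0$.

The largest quotient supported on a closed set is ${}^pH^0$ of the
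restriction to that set. Its formation commutes with smooth pull-back. By
Lemma \ref{radon}(ii), then, $\pF P_y(L)$ has no quotient supported on
$Y\setminus Y^\circ$. Applying this to the dual of $L$, we see that it has
no such subobject either. Hence $\pF P(L)\cong\IC(Y^\circ,M(L))$.

\subsection{Picard--Lefschetz Theory}

Restrict $\hat A$ to $Y^\circ\times\C\times\creg$, and pull it back by the
covering
\[
O\times(c^*)^{reg}\to Y^\circ,\qquad(gZ,l)\mapsto gl.
\]
The covectors of type (b) become zero. Those of type (a) become
$t\,d(\tau-l(wy))$, at the points of the graphs $\tau=l(wy)$, $w\in W$. So
$\hat A$ is locally constant off these graphs. Wherever the $w$-th graph
does not meet the others, (S3) gives a local system $\Phi_w$ of vanishing
cycles along it. By Lemma \ref{radon}(ii), a path in the $\tau$-line from
$l(wy)$ to the far right, avoiding the other singular points, defines
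\[
\var_w:\Phi_w\to M_y(L)_{gl}.
\]
This map is flat when the point and the path vary continuously.

\begin{lemma}\label{hess}
We have $\Phi_1\cong L\otimes o$, naturally in $L$. Here $o$ is the
orientation system of a maximal negative subspace for the form
$a\mapsto\re\,l(a^2y)$ on $\fg/\fz$. For $l=\bar y$ and $g\in K$, it is the
orientation line of the $K$-orbit at $gy$.
\end{lemma}
\begin{proof}
By Proposition \ref{polar} for $V^*$, the formula $h(g(l+u'),y)=l(y)$,
with $u'\in U^*$, locally defines a holomorphic function on
$V^*\times\creg$. By Lemma \ref{radon}(i), $\Phi_1$ is the sheaf of
vanishing cycles of $J$ for $\tau-h$. Consider
\[
I=\{([x:t],\xi,\tau,y)\in\mathbb P(V\oplus\C)\times V^*\times\C\times\creg
\mid\xi(x)=\tau t\}.
\]
Extend $\phi^*L$ by zero from $X$ to $\mathbb P(V\oplus\C)\times\creg$,
and pull it back to $I$. The direct image of this sheaf under the proper
map forgetting $[x:t]$ is $J$.

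The variety $I$ is a bundle over $\mathbb P(V\oplus\C)\times\creg$, whose
fibers are hyperplanes in $V^*\times\C$. At $(gl,l(y),y)$, the
differential of $\tau-h$ along $V^*\times\C$ is $d\tau-(gy)\,d\xi$. It is
non-zero on each of these hyperplanes, except the one for $[gy:1]$. So the
vanishing cycles on $I$ are zero at all other points above $(gl,l(y),y)$.
By proper base change, $\Phi_1$ is the sheaf of vanishing cycles of
$\phi^*L$ for the function $\xi(x)-h(\xi,y)$ on $X\times V^*$, along the
manifold of points $(gy,y,gl)$.

These points are critical, by (\ref{conormal}). A normal slice is given
by $(g\exp(a)(y+u),\,y,\,g(l+u'))$, where $u\in U$, $u'\in U^*$, and $a$
lies in a complement to $\fz$. On this slice the function equals
\[
\tfrac12\,l(a^2y)+u'(u)+\mbox{terms of order at least three}.
\]
The symmetric form $l(aa'y)$ is non-degenerate on $\fg/\fz$. Indeed, if
$a$ is in its kernel, then $al$ annihilates $\fg\cdot y=\fg\cdot c$ as
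well as $c\oplus U$. So $al=0$, and $a\in\fz$. Thus the function is
Morse--Bott, and its vanishing cycles are $L$, twisted by the orientations
of the negative bundle. The term $u'(u)$ contributes a bundle isomorphic to
that with fiber $U$, which has its complex orientation. Finally, for
$l=\bar y$ and $a$ in the Lie algebra of $K$, we have
$l(a^2y)=-\|ay\|^2$.
\end{proof}

Fix $l=\bar v$ and $g=1$. Call $y$ {\em generic} if the numbers $l(wy)$
have distinct real parts and distinct imaginary parts. For generic $y$,
define the $\var_w$ by horizontal rays. Since $p_!\hat A=0$, (S4) gives
\begin{equation}\label{basis}
\bigoplus_w\var_w:\ \bigoplus_w\Phi_w\ \cong\ M_y(L)_l.
\end{equation}
By symmetry, $\Phi_w$ for $(y,L)$ is $\Phi_1$ for $(wy,wL)$. So
$\rank M(L)=|W|\cdot\rank L$, which completes the proof of part (i).

Call $y$ {\em dominant} if $\re\,l(y)>\re\,l(wy)$ for all $w\ne1$. The
dominant points form an open convex subset of $\creg$, which contains $v$
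by the Cauchy--Schwarz inequality. The horizontal map $\var_1$ is defined
on all of it. Let $\Phi(L)\subset M(L)_l$ be its image at $y=v$. Letting
$gZ$ vary, we see that $\Phi(L)$ is a $\pi_1(O)$-submodule, naturally
isomorphic to $L\otimes\eps$.

The use of straight segments in the next proof is taken from [Gr3,
Section 3], where it repairs a gap in [Gr2].

\begin{lemma}\label{gen}
There are lifts $b_w\in B_W$ of the elements of $W$, independent of $L$,
such that
\[
M(L)_l=\bigoplus_{w\in W}\mu(b_w)^{-1}\Phi(wL).
\]
\end{lemma}
\begin{proof}
Fix a generic $y_0$ near $v$. Given $w$, choose a generic $y_1$ near
$w^{-1}v$, so that the numbers $l(w'y_\theta)$, $w'\in W$, stay distinct on
the segment $y_\theta=(1-\theta)y_0+\theta y_1$. This is possible, because
we only need to avoid finitely many complex hyperplanes. The segment lies
in $\creg$, and defines $b_w$. Trivialize $M_y(L)_l$ and the $\Phi_{w'}$
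along it. Since $wy_1$ is dominant, the image of $\var_w$ at $\theta=1$ is
$\mu(b_w)^{-1}\Phi(wL)$.

Let $\Sigma(\theta)$ be the set of $w'$ with
$\re\,l(w'y_\theta)>\re\,l(wy_\theta)$. These inequalities are affine in
$\theta$, and $\Sigma(1)$ is empty. So $\Sigma(\theta)$ decreases with
$\theta$. Let $N$ be the sum of the images at $\theta=0$ of the
$\var_{w'}$ with $w'\in\Sigma(0)$.

A horizontal map $\var_{w'}$ is constant in $\theta$, except at the
finitely many moments when other singular points cross its ray. By (S4),
it then changes by a map into the sum of the images of their variations.
These points are to the right of $l(w'y_\theta)$. So their indices lie in
$\Sigma(\theta)$, if $w'\in\Sigma(\theta)\cup\{w\}$. By induction on the
crossings, $\var_{w'}$ takes values in $N$ for $w'\in\Sigma(\theta)$, and
$\var_w$ is constant modulo $N$.

Order $W$ by $\re\,l(wy_0)$. We have shown that the maps $\var_w$ at the
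ends of the segments differ from the isomorphism (\ref{basis}) at $y_0$ by
a unitriangular matrix.
\end{proof}

We now define a map of local systems
\[
\kappa:\eps\otimes\cI(L)\to M(L).
\]
The stalk of $\cI(L)$ at $x\in K\cdot\creg$ is the sum of the spaces
$L_{\phi(x,y)}$, over the homotopy classes of paths to $v$ from the points
$y$ with $f(y)=f(x)$. Write $x=ky$, with $k\in K$. At the point
$(kZ,\bar y,y)$, the singular value $\bar y(y)$ is to the right of all
others. So Lemma \ref{hess} and the horizontal map $\var_1$ give
$\eps_x\otimes L_{\phi(x,y)}\to M_y(L)_{\bar x}$. We define $\kappa$ as this
map, followed by transport along the path.

The map $\kappa$ is flat in $x$ and natural in $L$. It commutes with each
$\mu(b)$, since on both sides $\mu(b)$ moves the end point $v$. At $x=v$, it
sends the summand of the constant path onto $\Phi(L)$. By Lemma \ref{gen},
$\kappa$ is surjective. That summand generates the induced representation
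$\cI(L)_v$. Hence $\Phi(L)$ generates $M(L)_l$ under holonomy.

By part (i), $\Hom(P(L),P(L'))=\Hom(M(L),M(L'))$. Restriction to
$\Phi(L)$ therefore gives an injection
\begin{equation}\label{res}
\Hom(P(L),P(L'))\to\Hom_{\pi_1(O)}(\Phi(L),M(L')_l)
=\bigoplus_w\Hom(L,wL'),
\end{equation}
where the equality comes from Lemma \ref{gen}. It sends
$\mu(b_w)^{-1}P(\alpha_w)$ to $\alpha_w$. This proves part (ii).

\subsection{The Endomorphism Ring}

Let $L$ be irreducible. By part (ii), the map $\cA_L\to\End P(L)$ is
surjective, and its target has dimension $|W_L|$.

\begin{lemma}\label{deg}
We have $\deg R_\sigma=n_\sigma/e_\sigma$.
\end{lemma}
\begin{proof}
Moving the base point, we may assume that $v$ lies in a small ball about a
general point of $c_\sigma$, and that $\hat\sigma$ lifts to a path in this
ball. For $y$ in the ball and off $c_\sigma$, the $n_\sigma$ numbers
$l(\sigma^jy)$ are distinct. They lie in a right half-plane containing no
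other $l(wy)$. Let $S(L)\subset M_y(L)_l$ be the sum of the images of
their variations along paths in this half-plane. It is flat in $y$, and
has dimension $n_\sigma\rank L$. Hence it is preserved by $T_\sigma$.

The segments defining the $b_{\sigma^j}$ stay in the ball. So these braids
are powers of $\hat\sigma$, and
$S(L)=\bigoplus_j\mu(b_{\sigma^j})^{-1}\Phi(\sigma^jL)$. By (\ref{res}),
the image of $\C[T_\sigma^{\pm1}]$ in $\End P(L)$ embeds in
$\bigoplus_j\Hom(L,\sigma^jL)$, which has dimension $n_\sigma/e_\sigma$. This
image also contains the $n_\sigma/e_\sigma$ independent elements of part
(ii) which correspond to the $\sigma^j\in W_L$.
\end{proof}

To prove part (iii), it remains to show that $\dim\cH_L\le|W_L|$. We do this
by finding a reflection subgroup over which $\hat B_L$ splits.

If $b\in B_L$ commutes with $\hat\sigma$, then a lift of $b$ conjugates
$T_\sigma$ to $\chi_\sigma(b)T_\sigma$, for a character $\chi_\sigma$. Let
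$k_\sigma$ be the order of $\chi_\sigma$. It divides $n_\sigma/e_\sigma$,
because $\hat B_L$ is pulled back from $W_L$. It depends only on the
$W_L$-orbit of $c_\sigma$. Conjugate elements have the same minimal
polynomial, and $R_\sigma(0)\ne0$. So $R_\sigma$ is a polynomial in
$z^{k_\sigma}$, of degree $n'_\sigma=n_\sigma/(e_\sigma k_\sigma)$ in that
variable.

Let $W'\subset W_L$ be generated by all the $\sigma^{e_\sigma k_\sigma}$.
Take the product of the equations of the hyperplanes in the $W_L$-orbit of
$c_\sigma$, and raise it to the power $n'_\sigma$. By the remark in Section
2.3, this polynomial is $W'$-invariant. Hence $W'\cap\langle\sigma\rangle$
has order exactly $n'_\sigma$. The preimage $B'$ of $W'$ in $B_W$ is the
fundamental group of $\Omega=\creg/W'$. This is a hypersurface complement
in the affine space $c/W'$, and its meridians are the
$\hat\sigma^{e_\sigma k_\sigma}$.

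{\bf Claim:} The extension $\hat B_L$ splits over $B'$.

The group $H^2(B',\C^*)$ embeds in
$H^2(\Omega,\C^*)=\Hom(H_2(\Omega,\Z),\C^*)$. Remove from $c/W'$ the images of
the pairwise intersections of the reflection hyperplanes of $W$. These have
codimension two, so the remaining space has $H_2=0$. It is the union of
$\Omega$ and a smooth divisor. By the Gysin sequence, $H_2(\Omega,\Z)$ is
generated by the tori obtained as tubes over loops in this divisor. The
fundamental group of such a torus maps to the group generated by a meridian
$\hat\sigma^{e_\sigma k_\sigma}$ and an element $b\in B'$. The loop $b$ stays
in a punctured tubular neighborhood of the smooth part of $f(c_\sigma)$, so
it commutes with $\hat\sigma$. The class of the extension, evaluated on the
torus, is the commutator of lifts of these two elements. This equals
$\chi_\sigma(b)^{k_\sigma}=1$, and the claim follows.

Choose a splitting. In $\cH_L$, each meridian now satisfies a relation of
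degree $n'_\sigma$ with non-zero constant term. When $n'_\sigma=1$, the
meridian is a scalar. The group $H_1(\Omega,\Z)$ is free on the meridians of
the irreducible components of the hypersurface. So we can change the
splitting by a character, to make all of these scalars equal to $1$. The map
$B'\to\cH_L$ then factors through the braid group of $W'$. By Theorem
\ref{bmr}, its image spans a space of dimension at most $|W'|$. As $\cH_L$ is
spanned by $[W_L:W']$ translates of this space, $\dim\cH_L\le|W_L|$. This
proves part (iii).

Finally, $B_L$ permutes the summands of a stalk of $\cI(L)$ freely, with
$[W:W_L]$ orbits. So this stalk is a free $\cA_L$-module of rank
$[W:W_L]\rank L$. The surjection $\kappa$ factors through
$\eps\otimes(\cH_L\otimes_{\cA_L}\cI(L))$, which has rank $|W|\cdot\rank L$.
Comparing ranks proves part (iv).

\section{Rank One Representations and the Polynomials $R_\sigma$}

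Fix a primitive reflection $\sigma$, and a point $v_1\in c_\sigma$ lying on
no other reflection hyperplane. Let $G_\sigma$ be the identity component of
the stabilizer of $v_1$. Write the slice $(\fg\cdot v_1)^\perp$ as an
orthogonal sum $c_\sigma\oplus V_\sigma$. By [DK] (see [Gr2, Proposition
5.1]), $G_\sigma$ fixes $c_\sigma$, and $G_\sigma\,|\,V_\sigma$ is polar,
with the line $c\cap V_\sigma$ as a Cartan subspace. Its Weyl group
$W_\sigma$ is a subgroup of $\langle\sigma\rangle$. The invariants of
$V_\sigma$ and of $V_\sigma^*$ are generated by homogeneous polynomials
$f_\sigma$ and $f_\sigma^*$, of degree $|W_\sigma|$.

\subsection{The Conjecture of Dadok and Kac}

\begin{thm}\label{local}
We have $W_\sigma=\langle\sigma\rangle$. In particular, the groups
$W_\sigma$ generate $W$, and the closed orbits of largest dimension are
exactly those meeting $\creg$.
\end{thm}
\begin{proof}
Let $j$ be the index of $W_\sigma$ in $\langle\sigma\rangle$. Let
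$\Delta\in\C[V]^G$ restrict on $c$ to the $n_\sigma$-th power of the product
of the equations of the hyperplanes in the $W$-orbit of $c_\sigma$. On the
slice, $\Delta$ is the product of $f_\sigma^j$ and an invariant which is
non-zero at $v_1$, as we see by restricting to $c$. The action map from
$G\times(c_\sigma\oplus V_\sigma)$ to $V$ is a submersion at $(1,v_1)$. So
$\Delta$ is the $j$-th power of a holomorphic function near $v_1$.

Let $D$ be any component of the hypersurface $\Delta=0$. It is
$G$-invariant, so $f(D)$ is closed. The fibers of $f$ have dimension $d-r$,
so $f(D)$ is all of the irreducible hypersurface $f(c_\sigma)$. Hence $D$
contains the closed orbit $G\cdot v_1$. It follows that the multiplicity of
$\Delta$ along $D$ is divisible by $j$.

Thus $\Delta=h^j$ for a polynomial $h$ on $V$. The group $G$ multiplies $h$
by $j$-th roots of unity. Being connected, it fixes $h$. Then $h|_c$ is
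$\sigma$-invariant, and vanishes to order $n_\sigma/j$ along $c_\sigma$. This
forces $j=1$.

In particular, $G_\sigma\not\subset Z$. So $\dim G\cdot v_1<\dim O$, and by
semicontinuity the same holds at every point of $c_\sigma$.
\end{proof}

\subsection{The Matrix $b$-Function}

Let $L$ be irreducible, and write $n=n_\sigma$, $e=e_\sigma$,
$T_\sigma=(\hat\sigma^e,\alpha)$. Moving the base point, we may assume that
$v=v_1+v_2$, with $v_2\in c\cap V_\sigma$ small, and that $\hat\sigma$ is given
by rotating $v_2$. Translation by $v_1$ embeds in $F$ the fiber $F_\sigma$ of
$f_\sigma$ through $v_2$. Let $V_\sigma^\circ=\{f_\sigma\ne0\}$. The
isomorphism $\alpha$ extends $L|_{F_\sigma}$ to a local system on the covering
of $V^\circ_\sigma$ defined by $f_\sigma^{1/e}$. Let $L_\sigma$ be its direct
image on $V_\sigma^\circ$. Choose an irreducible subquotient $N$ of
$L_\sigma$. Let $\cM$ be the module of algebraic sections of the regular
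connection whose horizontal sections are $N$.

The local system $N$ is equivariant for the universal cover of
$G_\sigma\times\C^*$, and the kernel of the covering acts on it by scalars.
After a twist by a character, $\cM$ is therefore the module of sections of an
equivariant vector bundle for a finite cover of $G_\sigma\times\C^*$. So the
Lie algebra $\fg_\sigma$ and the Euler field act on $\cM$ locally finitely and
semisimply. Choose an irreducible $\fg_\sigma$-module $\Theta$ which occurs in
$\cM$. Then $\Hom_{\fg_\sigma}(\Theta,\cM)$ is a graded free
$\C[f_\sigma^{\pm1}]$-module of finite rank $m\ge1$. Take a homogeneous basis
$u_1,\dots,u_m$, in which any two degrees congruent modulo $n$ are equal. We
define a matrix $B_\sigma(s)$ over $\C[s]$ by
\begin{equation}\label{bmatrix}
f_\sigma^*(\partial)\,(f_\sigma^{s+1}u_j)=
\sum_iB_\sigma(s)_{ij}\,f_\sigma^su_i.
\end{equation}
Its leading term is $s^n$ times the scalar
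$f_\sigma^{1-n}f_\sigma^*(df_\sigma)$. This is an invariant of degree zero,
hence a constant. It is non-zero, since $df_\sigma(v_2)$ is a non-zero multiple
of $\bar v_2$. So $\det B_\sigma$ has degree $mn$. For constant coefficients we
take $\Theta$ trivial and $u_1=1$, and obtain $b_\sigma$. Part (v) of Theorem
\ref{main} will be proved for every choice of $N$ and $\Theta$.

The next lemma uses the specialization in two steps from [Gr2, Theorem 5.2].
See [Na] for general results on commuting nearby cycles.

\begin{lemma}\label{reduce}
The minimal polynomial of the monodromy of $\psi_{f_\sigma}N$ is
$R_\sigma(z^e)$.
\end{lemma}
\begin{proof}
Let $P_1$ be the nearby cycles of $L$ along the arc $t'\mapsto v_1+t'v_2$. It
is a perverse sheaf on $E_1=f^{-1}(f(v_1))$, and $T_\sigma$ acts on it by
rotating $t'$. Let $\mathrm{Sp}$ be the functor which dilates a perverse sheaf
on $E_1$ by $t$, and then applies $\psi_t$. It is exact. The characteristic
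cycle of $\mathrm{Sp}\,B$ is the limit of the dilates of that of $B$ [Gi,
Section 5]. If $B\neq0$, this limit is effective and its support contains the
origin. So $\mathrm{Sp}$ is faithful.

Consider the family over $(t,t')\mapsto t(v_1+t'v_2)$. Applying
$\psi_t\psi_{t'}$ gives $\mathrm{Sp}\,P_1$, and applying $\psi_{t'}\psi_t$
gives $P(L)$. Both sheaves receive a natural map from the nearby cycles formed
with the universal cover of $\{tt'\ne0\}$. By $(*)$, the stalks of all three
sheaves are the cohomology of the Milnor fiber, and the two maps are
isomorphisms. They commute with $T_\sigma$. Hence $R_\sigma$ is the minimal
polynomial of $T_\sigma$ on $P_1$.

Let $E_\sigma=f_\sigma^{-1}(0)$. The action map
$G\times(c_\sigma\oplus V_\sigma)\to V$ is smooth along
$G\times(v_1+E_\sigma)$, and maps this set onto $E_1$. Indeed, $v_1$ lies in
the closure of every $G_\sigma$-orbit in $v_1+E_\sigma$, and of every $G$-orbit
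in $E_1$. By Theorem \ref{local}, the quotient of the slice maps to $Q$ by a
local isomorphism at $v_1$. So the pull-back of $P_1$ is locally constant
along $G$, and its restriction to $v_1+E_\sigma$ is the sheaf of nearby cycles
of $L|_{F_\sigma}$. Since $G$ is connected, an endomorphism of $P_1$ vanishes
if and only if its restriction does.

The sheaf $\psi_{f_\sigma}L_\sigma$ is a sum of $e$ sheaves of this kind. The
monodromy permutes them cyclically, and its $e$-th power acts on the first as
$T_\sigma$. So its minimal polynomial is $R_\sigma(z^e)$, of degree $n$.

The minimal polynomial for $N$ divides this one. The quotient of
$\pi_1(V_\sigma^\circ)$ by $\pi_1(F_\sigma)$ is cyclic. By Clifford theory,
$N|_{F_\sigma}$ is therefore the sum of the distinct translates of one
irreducible local system $L'$, and $N$ is obtained from $L'$ by the
construction which gave $L_\sigma$. Lemma \ref{deg}, applied to
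$G_\sigma\,|\,V_\sigma$ and $L'$, shows that the minimal polynomial for $N$ also
has degree $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (v)]
We work on the slice, and drop the subscript $\sigma$; thus $O$, $U$, and $Z$
now refer to $G_\sigma\,|\,V_\sigma$. Fix $\beta\in\C$, and put
$\zeta=e^{2\pi i\beta}$. Let $k(\zeta)$ be the multiplicity of $\zeta$ as a root
of the polynomial of Lemma \ref{reduce}. Let $\nu(\zeta)$ be the number of roots
of $\det B$ in $\beta+\Z$, with multiplicities. We must show that
$m\,k(\zeta)=\nu(\zeta)$. Both sides have sum $mn$ over all $\zeta$, so it
suffices to prove that $m\,k(\zeta)\le\nu(\zeta)$.

Let $\mathcal D$ be the Weyl algebra of $V$, and $\cM_0\subset\cM$ a finitely
generated $\C[V]$-submodule with $\cM_0[f^{-1}]=\cM$. The generalized
$\zeta$-eigenspace of the monodromy on $\psi_fN$ corresponds to the
$\mathcal D$-module
\[
\Psi=\bigl(\cM[s]f^s\big/\,\mathcal D[s]\,\cM_0f^{s+j_0}\bigr)_{(s-\beta)},
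\qquad j_0\gg0,
\]
where we localize at $s=\beta$ (see [BB, Section 4] or [Gi, Sections 3--5]). We
compute in two ways the multiplicity of $\Theta$ in
$\bar\Psi=\Psi/(f^*(\partial)-1)\Psi$.

The space $\Hom_\fg(\Theta,\Psi)$ is the sum of the subspaces $\Psi^j$,
$j\in\Z$, spanned over $\C[s]_{(s-\beta)}$ by the $f^{s+j}u_i$. We have
$\Psi^j=0$ for large $j$. The operator $f^*(\partial)$ maps $\Psi^{j+1}$ to
$\Psi^j$ by the matrix $B(s+j)$. So $\Psi^j$ is a quotient of the cokernel of a
finite product $B(s+j)B(s+j+1)\cdots$, and $\dim\Psi^j\le\nu(\zeta)$. Modulo
$f^*(\partial)-1$, the images of the $\Psi^j$ increase as $j\to-\infty$. So the
multiplicity is at most $\nu(\zeta)$.

On the other hand, $\bar\Psi$ is the restriction of the algebraic Fourier
transform of $\Psi$ to the fiber $f^*=1$. For monodromic regular holonomic
modules, this transform is regular and corresponds to $\pF$ [Br, Section 7].
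So, off $f^*=0$, it is the direct image of a regular connection on $Y^\circ$.
Apply part (iv) to the local system $L'$ above, and let $T$ be the
corresponding generator. The restriction of $\cI(L')$ to $O$ is
$\C[T^{\pm1}]\otimes N|_O$. Hence our connection restricts on $O$ to $k(\zeta)$
copies of $\eps\otimes N|_O$.

The normal bundle of $O$ in the fiber $f^*=1$ is $G\times^ZU^*$. The Fourier
transform twists the action of $\fg$ by $\det V$. Filtering $\bar\Psi$ by the
order of normal derivatives, we find that it is isomorphic, as a $\fg$-module,
to $k(\zeta)$ copies of the space of sections over $O$ of
\[
N\otimes\eps\otimes\Sym U^*\otimes\det U^*\otimes\det V.
\]
As characters of $Z$, we have $\det U^*\otimes\det V=\det(\fg/\fz)=\eps$, and
$\eps^2=1$. What remains is the space of sections of $N\otimes\Sym U^*$. By
Proposition \ref{polar}(iii), this is $\cM/(f-1)\cM$, which contains $\Theta$
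exactly $m$ times. So the multiplicity equals $m\,k(\zeta)$, and the proof is
complete.
\end{proof}

\end{document}
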